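\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{numba}[thm]{\!\!}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bh}{\mathbf h}
\newcommand{\bv}{\mathbf v}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\title{Rigid Banach manifolds and manifolds of mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A separable Hilbert manifold is determined up to diffeomorphism by its homotopy type, and its diffeomorphism group is transitive on each component. We show that smooth Banach manifolds can instead be completely rigid. Let $E$ be a separable Banach space with a complemented copy of $\ell^p$, where $p$ is not an even integer. Then every separable metrizable topological manifold modelled on $E$ carries a continuum of pairwise non-diffeomorphic smooth structures, each with \emph{trivial diffeomorphism group}. The open unit ball of $E$ is not diffeomorphic to $E$. Thus the classification by homotopy type holds for manifolds modelled on $L^p$ exactly when $p$ is even. For $\ell^1$, Whitney's uniqueness of smoothings fails at every order of differentiability.

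The rigidity is present in manifolds of mappings. For large non-even $p$, each sublevel set of the $p$-energy in $W^{1,p}(K,M)$, viewed as an abstract smooth manifold, determines $M$. For a suitable convex target $U$, the smooth manifold $C^k(K,U)$ determines $K$. The proofs rest on a Schwarz lemma for real smooth maps.
\end{abstract}

\tableofcontents

\section*{Introduction and statement of results}
\addcontentsline{toc}{section}{Introduction and statement of results}

In finite dimensions, the diffeomorphism group of a connected manifold is transitive, an open ball is diffeomorphic to the whole space, and $C^1$-diffeomorphic manifolds are smoothly diffeomorphic. The classical theorems on infinite-dimensional manifolds show even more flexibility. Separable metrizable Banach manifolds are classified up to homeomorphism by their homotopy type \cite{Hen}. For Hilbert manifolds the same holds up to diffeomorphism \cite{BK,EE}, and Elworthy \cite{Elw} extended this to a class of Banach spaces with smooth partitions of unity.

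Many model spaces of global analysis have no smooth bump functions \cite{Kur,BF}, among them the Sobolev spaces $W^{k,p}$ for non-even~$p$. The Lie theory of Banach--Lie groupoids \cite{BGJP} and of current groupoids \cite{AGS} is set up over such spaces as well. There the lack of bump functions is a recurring obstacle (see \cite[Section~4]{AGS}), which is often removed by assuming smooth paracompactness, as in \cite{KS}. One would like to know whether only the proofs break down without this assumption, or the geometry itself changes. We show that it changes completely.

Throughout, $p\in[1,\infty[$ is \emph{not an even integer}, and $m:=\lceil p\rceil$. The next two theorems apply to $\ell^p$, $L^p[0,1]$, the spaces $W^{k,p}$ and the Schatten classes $S_p$.

\medskip\noindent
\textbf{Theorem A.} \emph{Let $E$ be a separable Banach space with a complemented subspace isomorphic to $\ell^p$. Let $M\neq\emptyset$ be a separable metrizable topological manifold modelled on~$E$. There are open sets $U_r\subseteq E$ for $r\in[1,2]$, all homeomorphic to $M$, with the following property: if $H\colon U_r\to U_s$ is a $C^{m+1}$-diffeomorphism, then $r=s$ and $H=\id$. For $M=E$ the sets $U_r$ can be chosen convex, and for $M=E=\ell^p$ bounded and convex.}

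\medskip
Rigidity is already visible in the unit ball.

\medskip\noindent
\textbf{Theorem B.} \emph{Let $E$ be a Banach space with a complemented subspace isomorphic to $\ell^p$.}
\begin{itemize}
\item[(a)] \emph{The derivative of a bounded $C^{m+1}$-map $E\to E$ is nowhere invertible. In particular, no bounded open subset of $E$ is $C^{m+1}$-diffeomorphic to $E$.}
\item[(b)] \emph{Every $C^{m+1}$-diffeomorphism of the open unit ball of $\ell^p$ fixes the origin.}
\end{itemize}

Belitskii and Rayskin \cite{BR} asked whether $\ell^p$ admits a bounded smooth self-map which is the identity near~$0$. By (a), it does not. Together with Elworthy's theorem, Theorems A and~B decide for which exponents the classical smooth theory holds (Corollary~\ref{dichotomy}).

For $p=1$, the order of differentiability in both theorems is optimal, and no finite order determines the next one.

\medskip\noindent
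\textbf{Theorem C.}
\begin{itemize}
\item[(a)] \emph{The open unit ball of $\ell^1$ and the bounded convex sets $U_r\subseteq\ell^1$ constructed for Theorem~A are $C^1$-diffeomorphic to $\ell^1$.}
\item[(b)] \emph{For each $k\in\N$ there are two open subsets of $\ell^1$ which are $C^k$-diffeomorphic but not $C^{k+1}$-diffeomorphic.}
\end{itemize}

We next turn to manifolds of mappings. Let $K$ be a compact connected Riemannian manifold (possibly with smooth boundary) and $M$ a Riemannian manifold, both of finite positive dimension. For $p>\dim K$ and $c>0$, consider the open submanifold
\[
\cW_c(K,M):=\{\gamma\in W^{1,p}(K,M)\colon \cE(\gamma)<c\},\qquad \cE(\gamma):=\int_K|d\gamma|^p .
\]

\noindent
\textbf{Theorem D.} \emph{Let $p>\max\{2,\dim K,\dim K'\}$. Every smooth diffeomorphism $\cW_c(K,M)\to\cW_{c'}(K',M')$ takes the constant maps onto the constant maps, and thus induces a diffeomorphism $M\to M'$.}

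\medskip
For example, $\cW_c([0,1],M)$ is homotopy equivalent to $M$. So the exotic smooth structures on $\R^4$ yield contractible manifolds of paths which are pairwise non-diffeomorphic. With a rigid target, one recovers the source manifold instead. We give $C^k(K,U)$ its canonical manifold structure \cite{AGS}, that of an open subset of $C^k(K,\ell^1)$.

\medskip\noindent
\textbf{Theorem E.} \emph{There is a bounded convex open set $U\subseteq\ell^1$ with the following property. Let $K$ and $L$ be non-empty closed smooth manifolds, $k\in\N\cup\{\infty\}$, and $H\colon C^k(K,U)\to C^k(L,U)$ a smooth diffeomorphism. Then $H(\gamma)=\gamma\circ\theta_\gamma$ for each $\gamma$, with a homeomorphism $\theta_\gamma\colon L\to K$. Moreover, $K$ and $L$ are diffeomorphic.}

\medskip
Section~\ref{sec:gpd} contains consequences for Lie groupoids, local additions and submersions. All rigidity statements come from one principle: for certain domains, the smooth structure knows a defining function of the boundary up to a smooth factor.

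\medskip\noindent
\textbf{Definition.} Let $E$ be a Banach space, $\pi\colon E\to\ell^p$ an operator with a continuous linear right inverse~$\iota$, and $D$ a compact operator from $E$ to a Banach space. Let $W\subseteq E$ be open and $R\colon W\to\R$ be continuous, both with respect to the seminorm $\|D\cdot\|$, and let $R$ be bounded above. We call
\[
U=\{z\in W\colon\delta_U(z)>0\},\qquad \delta_U(z):=R(z)-\|\pi z\|^p,
\]
an \emph{admissible domain}. No differentiability of $R$ is required.

\medskip
We write $\|T\|_e$ for the distance from an operator $T$ to the compact operators.

\medskip\noindent
\textbf{Theorem F.} \emph{Let $U\subseteq E$ and $V\subseteq E'$ be admissible domains, with operators $\pi$ and $\pi'$. If $H\colon U\to V$ is a $C^k$-diffeomorphism and $m+1\le k\le\infty$, then}
\[
\delta_V\circ H=u^p\,\delta_U
\]
\emph{for a positive $C^{k-1}$-function $u$. Moreover, $\|\pi'H'(z)A\|_e=u(z)\|\pi A\|_e$ for all $z\in U$ and all operators $A\colon\ell^p\to E$.}

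\medskip
The closest earlier results are the maximum principles for smooth real-valued functions due to Kurzweil \cite{Kur} and Bonic and Frampton \cite{BF}. Our Lemma~\ref{test} is a variant of their argument, and the use of variational principles in this context is standard (see \cite{DGZ,HJ}). The new step is to apply the argument to a scalar function which measures the \emph{derivative} of a map modulo compact operators. This turns the maximum principle into a Schwarz lemma. We use it as one uses the Carath\'eodory and Kobayashi metrics in complex analysis; compare \cite{BKU} for the holomorphic rigidity of $\ell^p$-balls.

Some hypothesis beyond the absence of bump functions is needed, since $x\mapsto\tanh\circ\,x$ is a diffeomorphism from $C[0,1]$ onto its open unit ball. We do not know whether there are rigid manifolds modelled on $C[0,1]$.

\section{Preliminaries}

Vector spaces are real, operators are continuous linear maps, and $\N=\{1,2,\ldots\}$. On Banach spaces, $C^k$ refers to Fr\'echet differentiability. For $k=\infty$ this agrees with Bastiani's notion \cite{GN}, which we use on the Fr\'echet space $C^\infty(K,\ell^1)$. We write $e_n$ for the unit vectors of $\ell^p$, $P_n$ for the projection onto the first $n$ coordinates, and $Q_n:=\id-P_n$. For $T\in\cL(\ell^p)$,
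\[
\|T\|_e=\lim_n\|Q_nT\|=\lim_n\|Q_nTQ_n\|.
\]
A continuous homogeneous polynomial is called \emph{compact} if it maps the unit ball to a relatively compact set.

\begin{numba}\label{facts}
We use three standard facts about $\ell^p$.
\begin{itemize}
\item[(a)] If $(w_n)$ is bounded and tends to $0$ coordinatewise, then $\|y+w_n\|^p-\|y\|^p-\|w_n\|^p\to0$ for each $y$.
\item[(b)] Continuous real-valued polynomials of degree $<p$ are weakly sequentially continuous \cite{Pel,BF}.
\item[(c)] Let $S\neq\emptyset$ be closed, bounded and convex, and let $\Phi\colon S\to\R$ be continuous and bounded below. Then there are $\xi\in(\ell^p)^*$ of arbitrarily small norm such that $\Phi+\xi$ attains its minimum on $S$. This is Stegall's variational principle \cite{Ste}, which applies because $\ell^p$ has the Radon--Nikod\'ym property.
\end{itemize}
\end{numba}

\begin{la}\label{test}
Let $T\in\cL(\ell^p)$ and $0<b<\|T\|_e$. Let $\mathcal P$ be a finite set of compact homogeneous polynomials from $\ell^p$ to Banach spaces, with degrees in $[1,p]$. Then there are unit vectors $h_i\in\ell^p$ and $b'>b$ such that $\|Th_i\|\to b'$ and $P(h_i)\to0$ for all $P\in\mathcal P$.
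\end{la}

\begin{proof}
We first find finitely supported unit vectors $g_i$, with supports tending to infinity, such that $Tg_i$ converges coordinatewise to some $v\in\ell^p$ and $\|Tg_i-v\|\to b'>b$. If $p>1$, use $\|TQ_i\|\geq\|T\|_e$; here $g_i\to0$ weakly and $v=0$. If $p=1$, fix $b''\in\,]b,\|T\|_e[$ and choose $g_i=e_{n_i}$ with $\|Q_iTg_i\|>b''$. Then $n_i\to\infty$, and a subsequence is as required. By compactness, we may also assume that $(P(g_i))$ converges for each $P\in\mathcal P$.

We claim that
\[
\lim_i\lim_jP(g_i-g_j)=0\qquad(P\in\mathcal P).
\]
All sequences involved are relatively compact, so weak limits are norm limits. If $\deg P<p$, the claim follows from \ref{facts}\,(b). If $\deg P=p$, then $p$ is odd, so $y\mapsto P(g_i-y)+P(y)$ has degree $<p$. (It is constant if $p=1$.) Thus $\lim_jP(g_i-g_j)=P(g_i)-\lim_jP(g_j)$, and the claim follows again.

By \ref{facts}\,(a), $\lim_i\lim_j\|T(g_i-g_j)\|^p=2(b')^p$. Hence $h_i:=2^{-1/p}(g_i-g_{j(i)})$ works if each $j(i)$ is large enough.
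\end{proof}

\section{A Schwarz lemma for smooth maps}

In this section we prove the basic estimate and deduce Theorems B and~F.

\begin{prop}[Schwarz lemma]\label{schwarz}
Let $\Psi$ be a compact operator from $\ell^p$ to a Banach space and
\[
S:=\{x\in\ell^p\colon\|x\|\le1,\ \|\Psi x\|\le1\}.
\]
If $F$ is a $C^{m+1}$-map from an open neighbourhood of $S$ to an admissible domain $V$, then
\[
\|\pi F'(0)\|_e^p\le\delta_V(F(0)).
\]
\end{prop}

\begin{proof}
Let $\pi$, $D$ and $R$ be the data defining $V$. Put $f:=\pi\circ F$ and $a:=\|f'(0)\|_e$. If the assertion is false, there are $b\in\,]0,a[$ and $\ve>0$ with
\[
\delta_V(F(0))+2\ve<b^p .
\]
By the Hahn--Banach Theorem, there is a linear functional $\tau$ on $\cL(\ell^p)$ with $|\tau|\le\|\cdot\|_e$ and $\tau(f'(0))=a$. The map
\[
G(x):=\big(\Psi x,\ D(F(x)-F(0)),\ \tau(f'(x))-a\big)
\]
is $C^m$ and vanishes at $0$. Its homogeneous Taylor terms at any point are compact polynomials. We use the sum norm on its range. For $\lambda>0$, let
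\[
\Phi(x):=b^p\|x\|^p-\|f(x)\|^p+\lambda\|G(x)\|\qquad(x\in S).
\]
Since $\|f\|^p<R\circ F\le\sup R$, this function is bounded below. By \ref{facts}\,(c), there is a functional $\xi$ with $\|\xi\|\le\ve$ such that $\Phi+\xi$ attains its minimum at some $x\in S$. Comparison with the value at $0$ gives
\begin{equation}\label{compare}
b^p\|x\|^p+\lambda\|G(x)\|\le R(F(x))-\|f(0)\|^p+\ve .
\end{equation}
In particular, $\|G(x)\|\le(\sup R+\ve)/\lambda$. Taking $\lambda$ large, we therefore achieve
\[
\|\Psi x\|<1,\qquad R(F(x))\le R(F(0))+\ve,\qquad \|f'(x)\|_e\geq\tau(f'(x))>b .
\]
Now \eqref{compare} yields $b^p\|x\|^p\le\delta_V(F(0))+2\ve<b^p$. So $x$ is an interior point of $S$.

By Taylor's Theorem, as $t\downarrow0$ we have, uniformly in unit vectors $h$,
\[
G(x+th)=G(x)+\sum_{1\le j\le p}t^jG_j(h)+o(t^p),\qquad
f(x+th)=f(x)+\sum_{1\le j\le p}t^jf_j(h)+o(t^p),
\]
where $G_j$ and $f_j$ are $j$-homogeneous polynomials. Let $J$ be the compact operator $(y_n)\mapsto(2^{-n}y_n)$ on $\ell^p$. Apply Lemma~\ref{test} to $T=f'(x)$ and the polynomials $\xi$, $J$, $G_j$ and $J\circ f_j$. We obtain $b'>b$ and unit vectors $h_i$ such that $h_i$ and all $f_j(h_i)$ tend to $0$ coordinatewise, and $\xi(h_i)\to0$. Note that $\|\sum_jt^jf_j(h_i)\|\geq t\|Th_i\|-O(t^2)$. Using \ref{facts}\,(a), we get
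\begin{align*}
\lim_i\|x+th_i\|^p&=\|x\|^p+t^p,\\
\liminf_i\|f(x+th_i)\|^p&\geq\|f(x)\|^p+(b't)^p-o(t^p),\\
\limsup_i\|G(x+th_i)\|&\le\|G(x)\|+o(t^p).
\end{align*}
Consequently,
\[
\limsup_i(\Phi+\xi)(x+th_i)\le(\Phi+\xi)(x)-\big((b')^p-b^p\big)t^p+o(t^p).
\]
For small $t>0$, the points $x+th_i$ lie in $S$, and this contradicts minimality.
\end{proof}

Taking a ball for $V$ and $\Psi=0$, we obtain:

\begin{cor}[Cauchy estimate]\label{cauchy}
Let $F$ be an $\ell^p$-valued $C^{m+1}$-map on the open ball of radius $\rho$ around $0$ in $\ell^p$. Then $\|F'(0)\|_e\le\rho^{-1}\sup\|F\|$.\qed
\end{cor}

The next lemma provides the differentiability of the factor $u$.

\begin{la}\label{factor}
Let $E$ and $E'$ be Banach spaces, and let $N$ and $N'$ be continuous seminorms on $\cL(\ell^p,E)$ and $\cL(\ell^p,E')$. Let $N(A_0)=1$. Let $z\mapsto S(z)$ be a $C^j$-map, $j\geq1$, from an open subset of a Banach space to the invertible operators $E\to E'$. Suppose that a positive function $u$ satisfies
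\[
N'(S(z)A)=u(z)N(A)\quad\text{for all $z$ and $A$.}
\]
Then $u$ is $C^j$. For each linear functional $\tau$ with $|\tau|\le N$ and $\tau(A_0)=1$, the directional derivatives satisfy
\begin{equation}\label{dlog}
\partial_v\log u=\tau\big(S^{-1}(\partial_vS)A_0\big).
\end{equation}
\end{la}

\begin{proof}
Such functionals $\tau$ exist by the Hahn--Banach Theorem. Put $\sigma(w,z):=\tau(S(w)^{-1}S(z)A_0)$. Then $\sigma(w,w)=1$ and $\sigma(w,z)\le N(S(w)^{-1}S(z)A_0)=u(z)/u(w)$. For $z$ near $w$, it follows that
\[
\log\sigma(w,z)\le\log u(z)-\log u(w)\le-\log\sigma(z,w).
\]
As functions of $z$, the outer terms vanish at $w$, and both have there the derivative given by the right-hand side of \eqref{dlog}. So $\log u$ is Fr\'echet differentiable with this derivative, which is $C^{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem F]
Let $z\in U$ and $A\in\cL(\ell^p,E)$ with $\|\pi A\|_e^p<\delta_U(z)$. Choose $n$ such that $(\|Q_n\pi z\|+\|Q_n\pi A\|)^p<\delta_U(z)$. For $\|x\|\le1$,
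\[
\|\pi(z+Ax)\|^p\le\big(\|\pi z\|+\|P_n\pi Ax\|\big)^p+\big(\|Q_n\pi z\|+\|Q_n\pi A\|\big)^p .
\]
Hence $z+Ax\in U$ if $\|x\|\le1$ and both $P_n\pi Ax$ and $DAx$ are small enough. So Proposition~\ref{schwarz} applies to $F(x):=H(z+Ax)$, with $\Psi$ a large multiple of $(P_n\pi A,DA)$. It gives $\|\pi'H'(z)A\|_e^p\le\delta_V(H(z))$.

Put $u:=(\delta_V\circ H/\delta_U)^{1/p}$. By homogeneity, $\|\pi'H'(z)A\|_e\le u(z)\|\pi A\|_e$ for all $A$. The same argument for $H^{-1}$ gives equality. By Lemma~\ref{factor} with $S=H'$ and $A_0=\iota$, the function $u$ is $C^{k-1}$.
\end{proof}

\begin{numba}\label{notsmooth}
A function of the form $|t|^p(a+o(1))$ with $a>0$ is not $C^m$ near $t=0$. Otherwise its Taylor polynomial of order $m$ would be non-zero, and the lowest term would be $a|t|^p$. This forces $p$ to be even.
\end{numba}

\begin{proof}[Proof of Theorem B]
(a) Let $\pi\colon E\to\ell^p$ be an operator with right inverse $\iota$. Suppose that $H\colon E\to E$ is bounded and $C^{m+1}$, and that $H'(z)$ is invertible. Then $F(x):=\pi H(z+H'(z)^{-1}\iota x)$ is bounded on $\ell^p$ and $F'(0)=\id$. This contradicts Corollary~\ref{cauchy} for large $\rho$.

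(b) Suppose that $y:=H(0)$ has a coordinate $y_i\neq0$. The curve $c(t):=H^{-1}(y+te_i)$ satisfies $c(0)=0$ and $c'(0)\neq0$. By Theorem~F,
\[
1-\|c(t)\|^p=u(c(t))^{-p}\big(1-\|y+te_i\|^p\big),
\]
and the right-hand side is $C^m$ near $0$. This contradicts \ref{notsmooth}.
\end{proof}

\section{Rigid manifolds}

By Theorem~F, a diffeomorphism has to respect the singularities of the defining function. We now place pairwise different singularities at a dense set of points.

\begin{numba}[Kinks]\label{kinks}
Let $\delta$ be a locally Lipschitz function with one-sided directional derivatives on an open subset of a Banach space. Its \emph{kink} at $z$ is
\[
\kappa_z(h):=\lim_{t\downarrow0}\frac{2\delta(z)-\delta(z+th)-\delta(z-th)}{2t}.
\]
The limit is unchanged if $t\mapsto z+th$ is replaced by any curve through $z$ with velocity $h$ at $t=0$. Multiplying $\delta$ by a differentiable function $g$ multiplies $\kappa_z$ by $g(z)$. So if $\delta_U$ and $\delta_V$ in Theorem~F are of this kind, then
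\begin{equation}\label{kinkinv}
\kappa^V_{H(z)}(H'(z)h)=u(z)^p\,\kappa^U_z(h).
\end{equation}
\end{numba}

\begin{numba}[The construction]\label{construction}
Let $E$ be separable and $\pi\colon E\to\ell^p$ an operator with a right inverse. Choose an injective compact operator $D\colon E\to\ell^2$ with dense image and $\|D\|\le1$. (Map $z$ to $(2^{-j}\xi_j(z))_j$ for a separating sequence of functionals $\xi_j$ of norm one, and identify the closure of the image with $\ell^2$.) Choose a dense sequence of distinct points $a_n\in E$ such that no $\pi a_n$ has a vanishing coordinate. Choose $\ve_n>0$ with $\sum_n\ve_n(1+\|Da_n\|_2)\le\frac14$, and put
\[
\varphi(z):=\sum_{n=1}^\infty\ve_n\|D(z-a_n)\|_{n+1},\qquad \delta_r(z):=r-\varphi(z)-\|\pi z\|^p .
\]
Here $\|\cdot\|_{n+1}\le\|\cdot\|_2$ is the norm of $\ell^{n+1}$. The function $\varphi\geq0$ is convex, $\varphi(0)\le\frac14$, and
\[
|\varphi(z)-\varphi(w)|\le\tfrac14\|D(z-w)\|_2 .
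\]
For each $W\subseteq E$ which is open with respect to $\|D\cdot\|_2$, we obtain admissible domains
\[
U_r:=\{z\in W\colon\delta_r(z)>0\},\qquad r\in[1,2].
\]
\end{numba}

\begin{la}\label{types}
The kink $\kappa_z$ of $\delta_r$ is a seminorm on $E$. The Hausdorff completion of $(E,\kappa_z)$ contains an isomorphic copy of $\ell^{n+1}$ if and only if $z=a_n$.
\end{la}

\begin{proof}
By dominated convergence, kinks can be computed term by term in the series for $\varphi$ and for the $\ell^1$-norm. The norm of $\ell^{n+1}$ is differentiable away from $0$. So $\varphi$ contributes $\ve_n\|Dh\|_{n+1}$ to $\kappa_z(h)$ if $z=a_n$, and nothing if $z$ is none of the $a_n$. The term $\|\pi z\|^p$ contributes nothing if $p>1$. If $p=1$, it contributes $\sum_{i\in I}|(\pi h)_i|$, where $I=\{i\colon(\pi z)_i=0\}$; this set is empty for $z=a_n$.

The completion is therefore isomorphic to $\ell^{n+1}$ if $z=a_n$, and to a subspace of $\ell^1$ at all other points. It remains to recall that $\ell^q$ does not embed in $\ell^{q'}$ for distinct $q,q'\in[1,\infty[$.
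\end{proof}

\begin{proof}[Proof of Theorem A]
Let $H\colon U_r\to U_s$ be a $C^{m+1}$-diffeomorphism between domains from \ref{construction}. By \eqref{kinkinv} and Lemma~\ref{types}, it fixes each $a_n\in U_r$. These points are dense in $U_r$, so $H=\id$ and $U_r=U_s$. It remains to choose $W$ so that the $U_r$ are distinct and homeomorphic to $M$.

We use the topological classification \cite{Hen,BP}: each separable metrizable manifold modelled on $E$ is homeomorphic to an open subset of $\ell^2$, and homotopy equivalent manifolds of this kind are homeomorphic. For $M=E$, take $W=E$. Then the $U_r$ are distinct, convex and non-empty. They are bounded if $E=\ell^p$ and $\pi=\id$.

In general, $M$ is homeomorphic to an open subset $O$ of the unit ball of $\ell^2$. As $\ell^p\cong\ell^p\times\ell^p$, we can write $E=\ell^p\times Y$ with $\dim Y=\infty$. Let $\pi$ be the first projection. Take $D=D_1\times D_2$ with values in $\ell^2\times\ell^2\cong\ell^2$, where both factors are compact and injective with dense image. Put $W:=\ell^p\times D_2^{-1}(O)$.

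For $y\in D_2^{-1}(O)$ we have $\varphi(0,y)\le\frac12$. Hence $\{x\colon(x,y)\in U_r\}$ is convex and contains $0$. It is bounded and increases strictly with $r$. So the $U_r$ are distinct, and they deformation retract onto $\{0\}\times D_2^{-1}(O)$. By a theorem of Palais \cite[Theorem~16]{Pal}, an operator between Banach spaces with dense image restricts to a homotopy equivalence over each open set. Thus $U_r\simeq O\simeq M$, and $U_r$ is homeomorphic to $M$.
\end{proof}

\begin{cor}\label{dichotomy}
Let $1\le q<\infty$ and $E=\ell^q$ or $E=L^q[0,1]$. For separable metrizable smooth manifolds modelled on $E$, the following are equivalent:
\begin{itemize}
\item[\textup{(a)}] $q$ is an even integer;
\item[\textup{(b)}] the open unit ball of $E$ is diffeomorphic to $E$;
\item[\textup{(c)}] the diffeomorphism group of each connected manifold is transitive;
\item[\textup{(d)}] homotopy equivalent manifolds are diffeomorphic.
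\end{itemize}
\end{cor}

\begin{proof}
By Theorems A and B, each of (b)--(d) implies (a). The converse implications are classical. If $q$ is even, then $\|\cdot\|^q$ is a polynomial. The map $x\mapsto(1+\|x\|^q)^{-1/q}x$ gives (b), and flows of cut-off constant vector fields give (c). Finally, $E$ has smooth partitions of unity and a Schauder basis, $E\cong E\times E$, and its general linear group is contractible \cite{Mit}. For such spaces, (d) is Elworthy's theorem \cite{Elw}.
\end{proof}

\subsection*{Finite order of differentiability}
\addcontentsline{toc}{subsection}{Finite order of differentiability}

In this subsection, $p=1$.

\begin{proof}[Proof of Theorem C\,(a)]
The sets in question have the form $U=\{\delta>0\}$, where $\delta=r-\varphi-\|\cdot\|$ and $\varphi$ is $\frac14$-Lipschitz. Thus $\delta$ is $\frac54$-Lipschitz and decreases when any coordinate moves away from $0$. In particular, $\delta(y)\le\delta(P_ny)\le\delta(0)$.

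On $U\cap\R^n$ there is a smooth function $d_n$ with
\[
\tfrac12\delta\le d_n\le2\delta,\qquad|\partial_id_n|\le2\ \ (i\le n),\qquad d_n-y_n\partial_nd_n>0.
\]
Indeed, a mollification $\delta^\ve$ of $\delta|_{\R^n}$ of radius $\ve$ satisfies $|\delta^\ve-\delta|\le\frac54\ve$, $|\partial_i\delta^\ve|\le\frac54$ and $y_n\partial_n\delta^\ve\le\frac54\ve$. Let $d_n:=\sum_j\chi_j\delta^{\ve_j}$ for a locally finite smooth partition of unity $(\chi_j)$ on $U\cap\R^n$ with compact supports. Then
\[
\partial_id_n=\sum_j\chi_j\partial_i\delta^{\ve_j}+\sum_j(\partial_i\chi_j)(\delta^{\ve_j}-\delta),
\]
so the three conditions hold if the $\ve_j$ are small enough.

Put $w_n(y):=1/d_n(P_ny)$ for $y\in U$. Then $1/(2\delta(0))\le w_n(y)\le2/\delta(y)$ and $\|w_n'(y)\|\le8/\delta(y)^2$. Define $H\colon U\to\ell^1$ by $H(y):=(w_n(y)y_n)_n$. Its coordinatewise derivative is
\[
\operatorname{diag}(w_n(y))+\sum_ny_n\,e_n\otimes w_n'(y).
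\]
By the bounds just given, this operator depends norm-continuously on $y$, so $H$ is $C^1$. The first summand is invertible and the second is compact. The sum is lower triangular with positive diagonal entries $(d_n-y_n\partial_nd_n)/d_n^2$, hence injective, hence invertible. So $H$ is a local $C^1$-diffeomorphism.

To see that $H$ is bijective, let $x\in\ell^1$. Given $(y_1,\ldots,y_{n-1})\in U\cap\R^{n-1}$, the $y_n$ with $(y_1,\ldots,y_n)\in U$ form a bounded open interval around $0$. The function $y_n\mapsto y_n/d_n$ maps it bijectively onto $\R$. So $H(y)=x$ determines $y_1,y_2,\ldots$ successively. We have $|y_n|\le2|x_n|\delta(P_ny)$. Hence $y\in\ell^1$ and $\delta(P_{n-1}y)\le(1+3|x_n|)\,\delta(P_ny)$. Thus $\delta(y)\geq\delta(0)e^{-3\|x\|}>0$, and $y\in U$.
\end{proof}

\begin{la}\label{constant}
In Theorem~F, let $p=1$ and let $U$ be connected. Then $u(z)=\tau_0(\pi'H'(z)\iota)$ for a linear functional $\tau_0$ on $\cL(\ell^1)$ with $|\tau_0|\le\|\cdot\|_e$.
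\end{la}

\begin{proof}
The norm of an operator $T$ on $\ell^1$ is $\sup_j\|Te_j\|$, so $\max_\pm\|\id\pm T\|=1+\|T\|$. Applying this to $Q_nTQ_n$ on $Q_n\ell^1$ gives the same identity for $\|\cdot\|_e$.

Let $S:=H'$ and $N(A):=\|\pi A\|_e$. At a given point and for a given direction $v$, put $B:=S^{-1}(\partial_vS)\iota-(\partial_v\log u)\iota$. Choose a sign with $N(\iota\pm B)=1+N(B)$, and a linear functional $\tau$ with $|\tau|\le N$ which takes this value at $\iota\pm B$. Then $\tau(\iota)=1$ and $|\tau(B)|=N(B)$. By \eqref{dlog}, $\tau(B)=0$. So $N(B)=0$, and Theorem~F shows that $\partial_v(\pi'S\iota/u)=\pi'SB/u$ is compact. Thus $\pi'S\iota/u$ is constant modulo compact operators. It has essential norm $1$, and we let $\tau_0$ be a norming functional.
\end{proof}

\begin{proof}[Proof of Theorem C\,(b)]
Let $g(t):=1+|t|^{k+1/2}$. In $\R\times\ell^1\cong\ell^1$, with $\pi(t,x)=x$, consider the admissible domains $U$ and $V$ defined by $\delta_U(t,x)=1/g(t)-\|x\|$ and $\delta_V(t,x)=1-\|x\|$. The map $(t,x)\mapsto(t,g(t)x)$ is a $C^k$-diffeomorphism $U\to V$.

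Suppose that $H\colon U\to V$ is a $C^{k+1}$-diffeomorphism. In both domains, the kink at $(t,x)$ has one-dimensional kernel exactly when $x=0$. By \eqref{kinkinv}, $H$ preserves the axis $x=0$, whence $u(t,0)=g(t)$.

Let $\Delta_\ve$ denote the forward difference of order $k+1$ and step $\ve$ in the variable $t$, taken at $t=0$. The $C^2$-maps $x\mapsto\Delta_\ve\,\pi H(\cdot,x)$ are uniformly $O(\ve^{k+1})$ on a fixed ball around $0$. Corollary~\ref{cauchy} and Lemma~\ref{constant} give $\Delta_\ve g=O(\ve^{k+1})$. But $\Delta_\ve g=\ve^{k+1/2}\Delta_1g$, and $\Delta_1g>0$ since $g^{(k)}$ is strictly increasing on $[0,\infty[$. This is a contradiction.
\end{proof}

\section{Manifolds of mappings}

\subsection*{Recovering the target}
\addcontentsline{toc}{subsection}{Recovering the target}

In this subsection, $p>\max\{2,\dim K\}$. Embed $M$ isometrically in some $\R^n$. Then $W^{1,p}(K,M)$ is a smooth submanifold of $W^{1,p}(K,\R^n)$. Its tangent space $T_\gamma$ at $\gamma$ consists of the $h$ with $h(s)\in T_{\gamma(s)}M$ for all $s$. Let $Z$ be the space of $L^p$-sections of $T^*K\otimes\R^n$, so that $\cE(\gamma)=\|d\gamma\|_Z^p$.

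We use three known facts. The inclusion $W^{1,p}\to C^0$ is compact. Each operator $\ell^p\to Z$ is compact as an operator to $L^2$, by Pitt's Theorem. Finally, the conclusion of \ref{facts}\,(a) holds for bounded sequences $(w_i)$ in $Z$ which tend to $0$ in $L^2$, by the Brezis--Lieb Lemma \cite{BL}.

\begin{la}\label{schwarzLp}
Let $S$ be as in Proposition~\ref{schwarz}, and let $f$ be a smooth $Z$-valued map on a neighbourhood of $S$ with $\|f\|^p<c$. Then $\|f'(0)\|_e^p\le c-\|f(0)\|^p$.
\end{la}

\begin{proof}
Let $T:=f'(0)$, $y:=f(0)$ and $\ve>0$. As $\|TQ_i\|\geq\|T\|_e$, there is a weakly null sequence of unit vectors $g_i$ with $\|Tg_i\|\to b\geq\|T\|_e$. Then $Tg_i\to0$ in $L^2$, hence in measure. After passing to a subsequence, we find disjoint measurable sets $B_1,B_2,\ldots$ with $\|1_{B_i}Tg_i\|\to b$ whose union has arbitrarily small measure. So we may assume that its complement $B_0$ satisfies $\|1_{B_0}y\|^p\geq\|y\|^p-\ve$.

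Let $\xi_0$ and $\xi_i$ be functionals of norm $\le1$, supported in $B_0$ and $B_i$, which norm $1_{B_0}y$ and $1_{B_i}Tg_i$, respectively. The operator $\Pi:=(\xi_0,\xi_1,\ldots)\colon Z\to\ell^p$ has norm $\le1$. It satisfies $\|\Pi y\|^p\geq\|y\|^p-\ve$ and $\|\Pi T\|_e\geq b$. Proposition~\ref{schwarz}, applied to $\Pi\circ f$, gives $b^p\le c-\|y\|^p+\ve$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $H$ be the diffeomorphism. Write $\delta:=c-\cE$ on its domain and $\tilde\delta:=c'-\cE$ on its range. For operators $A$ from $\ell^p$ to a tangent space of either manifold, put $N(A):=\|d\circ A\|_e$.

\emph{Step 1: We have $N(T_\gamma H\circ A)=u(\gamma)N(A)$, where $u:=(\tilde\delta\circ H/\delta)^{1/p}$.} Suppose that $N(A)^p<\delta(\gamma)$, and choose a compact operator $C$ with $\|d\circ A-C\|^p<\delta(\gamma)$. Let $\Psi$ be a large multiple of the compact operator
\[
(C,\,d\circ A,\,A)\colon\ell^p\to Z\times L^2\times C^0 .
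\]
Let $\rho$ be the normal projection onto $M$ from a tubular neighbourhood. Its derivative has norm $1$ along $M$. Given $\ve>0$, we can choose the multiple so large that $\gamma_x:=\rho\circ(\gamma+Ax)$ is defined for all $x\in S$ and
\[
\cE(\gamma_x)\le(1+\ve)\|d\gamma+d(Ax)\|^p\le(1+\ve)\big(\cE(\gamma)+\|d\circ A-C\|^p+\ve\big).
\]
The second inequality comes from the Brezis--Lieb Lemma. For small $\ve$, the right-hand side is less than $c$. The map $x\mapsto\gamma_x$ is smooth, with derivative $A$ at $0$. So Lemma~\ref{schwarzLp}, applied to $x\mapsto d(H(\gamma_x))$, gives $N(T_\gamma H\circ A)^p\le\tilde\delta(H(\gamma))$. Homogeneity and the same argument for $H^{-1}$ complete the step.

\emph{Step 2: The function $u$ is smooth.} For $(y,y')$ near the diagonal of $M\times M$, there are orthogonal matrices $O(y,y')$, depending smoothly on $(y,y')$, which take $T_yM$ onto $T_{y'}M$. (If $P$ and $P'$ are the orthogonal projections onto these spaces, take the orthogonal part of $P'P+(1-P')(1-P)$.) The maps $h\mapsto O(\gamma_0,\gamma)h$ trivialize the tangent bundle near $\gamma_0$. They preserve $N$, because $d(Oh)=O\,dh+(dO)h$ and $h\mapsto(dO)h$ is compact.

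Moreover, $N\neq0$. Indeed, a sequence of disjointly supported unit vectors in $T_{\gamma_0}$ defines an isometry $A$ on $\ell^p$, and if $d\circ A$ were compact, then so would be $A$. Thus Lemma~\ref{factor} applies to the tangent map of $H$ in these trivializations.

\emph{Step 3: Constant maps can be recognized.} Call $h\in T_\gamma$ \emph{regular} if it is the velocity at $0$ of a smooth curve $\gamma_t$ through $\gamma$ for which $t\mapsto\cE(\gamma_t)$ is smooth. By Step~2, $T_\gamma H$ takes the regular vectors onto the regular vectors.

If $\gamma$ is constant, then $\cE(\gamma_t)=|t|^p(\|dh\|^p+o(1))$. By \ref{notsmooth}, regular vectors satisfy $dh=0$, so they span a finite-dimensional space.

For arbitrary $\gamma$, let $X$ be a compactly supported smooth vector field on $M$, with flow $\phi_t$. Then
\[
\cE(\phi_t\circ\gamma)=\int_{\{d\gamma\neq0\}}|d\gamma|^p\,\Big|T\phi_t\circ\frac{d\gamma}{|d\gamma|}\Big|^p .
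\]
The second factor is smooth in $t$, and each of its $t$-derivatives is uniformly bounded for $|t|\le1$. So $X\circ\gamma$ is regular. If $\gamma$ is not constant, then $\gamma(K)$ is infinite, and these vectors span an infinite-dimensional space.

Hence $H$ takes the constant maps onto the constant maps. The induced bijection $M\to M'$ and its inverse are smooth, as the inclusions of the constant maps and the point evaluations are smooth.
\end{proof}

\subsection*{Recovering the source}
\addcontentsline{toc}{subsection}{Recovering the source}

In this subsection, $U=\{\delta>0\}$ is the set $U_1$ from \ref{construction}, with $W=E=\ell^1$ and $\pi=\id$. The proof of Theorem~E combines the Schwarz lemma with the extreme point argument familiar from the Banach--Stone Theorem.

\begin{numba}\label{Lambda}
Fix a free ultrafilter $\fu$ on $\N$. For a bounded sequence $\bv=(v_n)$ in $\ell^1$, put
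\[
|\bv|:=\lim_{j\to\infty}\lim_{n\to\fu}\|Q_jv_n\|.
\]
This is a non-zero lattice seminorm which is additive on positive sequences. The Hausdorff completion $\Lambda$ is therefore an abstract $L$-space. By Kakutani's Theorem, $\Lambda^*$ is isometric to the space of continuous functions on a compact space. So distinct extreme points of the unit ball of $\Lambda^*$ have distance~$2$. Each $T\in\cL(\ell^1)$ acts termwise on $\Lambda$, with norm $\le\|T\|$.

The extreme points of the dual unit ball of $C(K,\Lambda)$ are exactly the functionals $\mu\circ\ev_s$, where $s\in K$ and $\mu$ is an extreme point of the unit ball of $\Lambda^*$ (see \cite{RS}).
\end{numba}

A bounded sequence $\bh=(h_n)$ in $C^k(K,\ell^1)$ is uniformly Lipschitz, so $s\mapsto\bh(s):=(h_n(s))$ defines an element of $C(K,\Lambda)$. These elements form a dense subspace, as they include all $g\bv$ with $g\in C^\infty(K,\R)$. Let $H$ be as in Theorem~E, and let $H'(\gamma)$ act termwise on sequences.

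\begin{la}\label{isometry}
For each $\gamma\in C^k(K,U)$, the assignment
\[
\frac{\bh}{\delta\circ\gamma}\longmapsto\frac{H'(\gamma)\bh}{\delta\circ H(\gamma)}
\]
extends to a surjective linear isometry $C(K,\Lambda)\to C(L,\Lambda)$.
\end{la}

\begin{proof}
Suppose that $|\bh(s)|<\delta(\gamma(s))$ for all $s\in K$. By equicontinuity and compactness, there are $j\in\N$, $\eta>0$ and $I\in\fu$ with $\|Q_jh_n(s)\|\le\delta(\gamma(s))-\eta$ for all $s\in K$ and $n\in I$. Define $A\colon\ell^1\to C^k(K,\ell^1)$ by $Ax:=\sum_{n\in I}x_nh_n$. For $\|x\|\le1$,
\[
\delta\big(\gamma(s)+(Ax)(s)\big)\geq\eta-\|P_j(Ax)(s)\|-\|D(Ax)(s)\|_2 .
\]
By Ascoli's Theorem, $x\mapsto(P_j\circ Ax,D\circ Ax)\in C(K,\R^j\times\ell^2)$ is a compact operator. So for $t\in L$, Proposition~\ref{schwarz} applies to $x\mapsto H(\gamma+Ax)(t)$ and yields
\[
|(H'(\gamma)\bh)(t)|\le\|\ev_t\circ H'(\gamma)\circ A\|_e\le\delta(H(\gamma)(t)).
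\]
Thus the assignment is well defined and has norm $\le1$. The same holds for $H^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem E]
Fix an extreme point $\lambda$ of the unit ball of $\Lambda^*$. By Lemma~\ref{isometry} and \ref{Lambda}, each pair $(\gamma,t)\in C^k(K,U)\times L$ determines a point $\theta=\theta_\gamma(t)\in K$ and an extreme point $\mu$ such that, for all $\bh$,
\begin{equation}\label{stone}
\lambda\big((H'(\gamma)\bh)(t)\big)=u\,\mu(\bh(\theta)),\qquad\text{where}\quad \delta(H(\gamma)(t))=u\,\delta(\gamma(\theta)).
\end{equation}

We first study the dependence on $(\gamma,t)$. For an operator $A\colon\ell^1\to C^k(K,\ell^1)$, the operator $\ev_t\circ H'(\gamma)\circ A\in\cL(\ell^1)$ depends norm-continuously on $(\gamma,t)$, and smoothly on $\gamma$ along finite-dimensional affine subspaces. This follows from the smoothness of $H$ and the equicontinuity of bounded subsets of $C^k(L,\ell^1)$. Taking sequences of constant maps in \eqref{stone}, we see that $u\mu\in\Lambda^*$ is norm-continuous in $(\gamma,t)$. So $\mu=u\mu/\|u\mu\|$ is locally constant, by \ref{Lambda}. Now choose $\bv$ with $\mu(\bv)=1$ and take $\bh=g\bv$ with $g\in C^\infty(K,\R)$. The right-hand side of the first equation in \eqref{stone} becomes $u\,g(\theta)$. It follows that $u$ and $\theta$ are continuous in $(\gamma,t)$, and smooth in $\gamma$ along finite-dimensional affine subspaces.

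Fix $t$ and $\gamma$. For $h\in C^k(K,\ell^1)$, the curve $\ve\mapsto(\gamma+\ve h)(\theta_{\gamma+\ve h}(t))$ has a velocity $Bh$ at $0$ which is linear in $h$. Taking kinks in the second equation of \eqref{stone} gives
\[
\kappa_{H(\gamma)(t)}\big((H'(\gamma)h)(t)\big)=u\,\kappa_{\gamma(\theta)}(Bh).
\]
The map $h\mapsto(H'(\gamma)h)(t)$ is onto $\ell^1$. So the completion belonging to $\kappa_{H(\gamma)(t)}$ embeds in the one belonging to $\kappa_{\gamma(\theta)}$. By Lemma~\ref{types}, $H(\gamma)(t)=a_n$ implies $\gamma(\theta)=a_n$. The $\gamma$ with $H(\gamma)(t)\in\{a_n\colon n\in\N\}$ are dense, since $\ev_t\circ H$ is an open map. By continuity, $H(\gamma)=\gamma\circ\theta_\gamma$ for all $\gamma$.

In the same way, $H^{-1}(\eta)=\eta\circ\sigma_\eta$ with $\sigma_\eta(s)\in L$ continuous in $(\eta,s)$. Embeddings form an open subset of $C^k(K,U)$. They are dense: approximate $\gamma$ by $P_n\circ\gamma$ and add a small embedding in further coordinates. Hence the $\gamma$ for which both $\gamma$ and $H(\gamma)$ are embeddings are dense. For these, $\theta_\gamma=\gamma^{-1}\circ H(\gamma)$ and $\sigma_{H(\gamma)}$ are mutually inverse $C^k$-maps. By continuity, they are mutually inverse for all $\gamma$. Finally, $K$ and $L$ are $C^1$-diffeomorphic and finite-dimensional, hence diffeomorphic.
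\end{proof}

\section{Lie groupoids, local additions and submersions}\label{sec:gpd}

In a finite-dimensional Lie groupoid with connected source fibres, every arrow lies on a global bisection. This underlies the reconstruction of Lie groupoids from their bisection groups \cite{SW}. It fails for Banach--Lie groupoids in the strongest possible way.

\begin{cor}
There is a continuum of pairwise non-isomorphic transitive Banach--Lie groupoids modelled on $\ell^p$, with contractible base and source fibres, whose only bisection is the unit section.
\end{cor}

\begin{proof}
Take the pair groupoids $U_r\times U_r\rightrightarrows U_r$ of the convex sets in Theorem~A. Their bisections correspond to the diffeomorphisms of $U_r$.
\end{proof}

Local additions are defined on a neighbourhood of the zero section in \cite{AGS}, and on the whole tangent bundle elsewhere in the literature. The two conventions are not equivalent.

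\begin{exa}
Let $V\neq\emptyset$ be a bounded open subset of a space $E$ as in Theorem~B. It has the local addition $(z,v)\mapsto z+v$. It has no local addition defined on all of $TV$. Indeed, the restriction to a tangent space would be a diffeomorphism from $E$ onto an open subset of $V$, contrary to Theorem~B\,(a).
\end{exa}

Finally, smooth local triviality of a submersion cannot be read off from its fibres and its topological type.

\begin{exa}
Let $B$ be the open unit ball of $\ell^p$ and $P:=\{(t,x)\in\R\times\ell^p\colon\|x\|^p<1-|t|\}$. The projection $P\to\,]{-1},1[$ is a smooth submersion and a trivial topological bundle, and all fibres are diffeomorphic to $B$. It has no smooth trivialization over any interval $I=\,]{-\ve},\ve[$.

In fact, a trivialization would be a fibre-preserving diffeomorphism between the admissible domains $I\times B$ and $P\cap(I\times\ell^p)$. In the first, the kink vanishes at $(0,x)$ if no coordinate of $x$ is zero. In the second, the term $|t|$ makes the kink non-zero on the whole fibre over $0$. This contradicts \eqref{kinkinv}.
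\end{exa}

\end{document}
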